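\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{conj}[lemm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title[Supports of pseudo-effective classes]{Supports of pseudo-effective classes with zero pushforward}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Debarre, Jiang, and Voisin conjectured that a pseudo-effective homology class whose pushforward by a morphism of complex projective varieties vanishes is a linear combination of classes of contracted subvarieties. We prove, for all morphisms and all $k$, that such a class of dimension $k$ is a combination of Hodge classes lying over an algebraic subset of dimension less than $k$. We deduce that the conjecture follows from the equality of numerical and homological equivalence, hence from the Hodge conjecture. We obtain it unconditionally in codimension 2, for morphisms with fibers of dimension at most 2, and, modulo numerical equivalence, for classes of surfaces. The proof rests on an inequality of Castelnuovo--Severi type for cycles of any dimension.
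\end{abstract}

\maketitle

\section{Introduction and results}

Varieties are complex, projective, and irreducible. Fix a morphism of varieties $\phi:X\to Y$ and an integer $k\ge1$. A class in $H_{2k}(X,\R)$ is {\em algebraic} if it is a real linear combination of classes of subvarieties, and {\em pseudo-effective} if it is a limit of such combinations with nonnegative coefficients. A $k$-dimensional subvariety $Z\subset X$ is {\em contracted} if $\dim(\phi(Z))<k$.

An effective cycle whose class is killed by $\phi_*$ has only contracted components. A limit of effective classes, however, can be killed by $\phi_*$ although none of the approximating cycles has a contracted component. Debarre, Jiang, and Voisin predicted that contracted subvarieties still account for such limits (\cite[Conjecture 1.1]{djv}).

\begin{conj}[Weak Conjecture]\label{weak}
If $\alpha\in H_{2k}(X,\R)$ is pseudo-effective and $\phi_*\alpha=0$, then $\alpha$ is a real linear combination of classes of contracted subvarieties.
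\end{conj}

They proved this for finite morphisms, for curves, and for divisors on smooth varieties. Fulger and Lehmann studied the {\em numerical Weak Conjecture}, in which homology is replaced by the space of real $k$-cycles modulo numerical equivalence. They established it, among other cases, for fourfolds and for movable classes when the relative dimension is 1 (\cite{fl1}), and when $Y$ is smooth and all fibers have $CH_0\otimes\Q=\Q$ (\cite{fl2}). As far as we know, neither version was known to follow from the Hodge conjecture.

Conjecture \ref{weak} makes two assertions: that $\alpha$ comes from the preimage of an algebraic subset of $Y$ of dimension $<k$, and that it is represented there by a cycle. Our main result proves the first assertion in full generality.

\begin{theo}\label{main}
Let $\phi:X\to Y$ be a morphism of complex projective varieties and let $\alpha\in H_{2k}(X,\R)$ be a pseudo-effective class with $\phi_*\alpha=0$. There is a closed algebraic subset $W\subset\phi(X)$ of dimension $<k$ with the following property. If $j:T\to X$ is the disjoint union of desingularizations of the components of $\phi^{-1}(W)$, then $\alpha=j_*\alpha'$, where $\alpha'$ is a real linear combination of Hodge classes in $H_{2k}(T,\Q)$.
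\end{theo}

The second assertion then becomes a case of the standard conjectures. Recall that Grothendieck's Conjecture $D$ says that numerically trivial cycles on smooth varieties have zero class in rational cohomology. It follows from the Lefschetz standard conjecture, and so from the Hodge conjecture (\cite{kle}). It is known for cycles of codimension at most 2 and for abelian varieties (\cite{lie}).

\begin{theo}\label{cases}
{\rm (a)} Conjecture $D$ implies the Weak Conjecture for all $\phi$ and all $k$.

{\rm (b)} The Weak Conjecture holds if $k\ge\dim(X)-2$, or if all fibers of $\phi$ have dimension at most $2$, or if $k=2$ and $X$ is an abelian variety.

{\rm (c)} The numerical Weak Conjecture holds for $k\le2$ on every variety, and for all $k$ if $\dim(X)\le5$.
\end{theo}

We do not know how to remove the hypothesis in (a); see Remark \ref{abelian}. We make no claim about the two stronger conjectures of \cite{djv}, which concern convex cones and positive currents.

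Both theorems come from a quantitative statement. Let $h$ be an ample class on $X$ and let $\ell$ be the pullback of an ample class on $Y$. Define the degrees of $\alpha\in H_{2k}(X,\R)$ by
$$d_i(\alpha):=\langle\alpha,\ell^ih^{k-i}\rangle\qquad(0\le i\le k).$$
For $r\ge1$, let $\cS_r\subset H_{2k}(X,\R)$ be the sum of the spaces $f_*H_{2k}(T,\R)$, where $f:T\to X$ runs over all morphisms from smooth varieties such that $\dim(\phi f(T))<r$. Fix a norm on $H_{2k}(X,\R)$.

\begin{theo}\label{ineq}
Let $1\le r\le k$ and $0<\theta<\frac12$. Assume either that $r=k$, or that $\phi$ is a smooth morphism of smooth varieties. There is a constant $C$ such that every pseudo-effective class $\alpha\in H_{2k}(X,\R)$ satisfies
$$\dist(\alpha,\cS_r)\le C\,d_0(\alpha)^{1-\theta}\,d_r(\alpha)^{\theta}.$$
\end{theo}

For a projection of a product of two curves and $k=1$, this follows from the Castelnuovo--Severi inequality, with $\theta=\frac12$. The graphs of the multiplication maps of an elliptic curve show that no exponent $\theta>\frac12$ is possible.

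Here is the idea of the proof when $r=k$. We must bound $\int_Z\beta$ uniformly in $Z$, for a cohomology class $\beta$ orthogonal to $\cS_k$. We view $Z$ as a section of $Z\times_YX\to Z$ and pull $\beta$ back from the second factor. For a K\"ahler metric which almost comes from that factor, the fiber product has volume $O(d_k(Z))$, so $\beta$ has small Hodge norm. The norm of the section is controlled for a different metric. The two K\"ahler classes differ by a class which annihilates $\beta$, and this makes the Hodge norm of $\beta$ log-convex on the line joining them. The bound on $\beta$ can thus be carried from one metric to the other.

Section \ref{prelim} contains preliminaries and section \ref{convex} the convexity statement. Theorem \ref{ineq} is proved in section \ref{secineq}, and Theorems \ref{main} and \ref{cases} in section \ref{secweak}. In section \ref{products}, we show that a positive answer to a question on pseudo-effectivity raised in \cite[Remark 6.4]{djv} implies the generalized Hodge conjecture in coniveau 1 for the variety concerned, and is equivalent to it under Conjecture $D$. We also treat higher coniveau. The use of positivity and Hodge--Riemann relations to obtain geometric coniveau goes back to Voisin (\cite{voi1}; see also \cite{fu}).

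\section{Degrees and supports}\label{prelim}

Changing the two ample classes affects only the constant in Theorem \ref{ineq}. We will use three standard facts.

\begin{enumerate}
\item[(F1)] If $D$, $D'$, and $\ell$ are nef $\R$-divisor classes on a $k$-dimensional variety $Z$ and $D'-D$ is effective, then $\int_Z\ell^iD^{k-i}\le\int_Z\ell^i{D'}^{k-i}$. One sees this by replacing the factors one at a time.
\item[(F2)] Let $h$ be an ample class on a variety $X$. By Hironaka's theorem, there are a desingularization $\pi:X'\to X$, which is an isomorphism over the smooth locus, and an effective $\Q$-divisor $E$ lying over the singular locus, such that $\pi^*h-E$ is ample.
\item[(F3)] On a smooth variety, effective real $k$-cycles of bounded degree have bounded homology classes. Indeed, the integral of a fixed form over a cycle is at most a constant times its volume.
\end{enumerate}

The next lemma will dispose of the singularities of $X$ (compare \cite[Corollary 3.22]{fl3}).

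\begin{lemm}\label{strata}
There are finitely many morphisms $\pi_\nu:X_\nu\to X$, where $X_\nu$ is smooth of dimension $\le\dim(X)$, and ample classes $h_\nu$ on $X_\nu$, with the following property. Each $k$-dimensional subvariety $Z\subset X$ is the birational image of a subvariety $Z'$ of some $X_\nu$ such that $d_i(Z')\le d_i(Z)$ for all $i$. Here degrees on $X_\nu$ are computed with $h_\nu$ and $\pi_\nu^*\ell$.
\end{lemm}

\begin{proof}
Take for $\pi_1$ the map of (F2), with $h_1=\pi_1^*h-E$. If $Z$ meets the smooth locus, its strict transform has the required property by (F1). For the other $Z$, use induction on the dimension, applied to the components of the singular locus.
\end{proof}

In particular, (F3) also holds on singular varieties.

\begin{lemm}\label{support}
There is a closed algebraic subset $W\subset\phi(X)$ of dimension $<r$ such that $\cS_r=j_*H_{2k}(T,\R)$, where $j:T\to X$ is the disjoint union of any desingularizations of the components of $\phi^{-1}(W)$.
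\end{lemm}

\begin{proof}
Finitely many morphisms $f_\nu:T_\nu\to X$ suffice to span $\cS_r$. Let $W$ be the union of the $\phi f_\nu(T_\nu)$. Some component of $T_\nu\times_XT$ dominates $T_\nu$; let $T'_\nu$ be a desingularization of it. A surjective morphism of smooth varieties is surjective on real homology, so $T_\nu$ and $T'_\nu$ have the same image in $H_{2k}(X,\R)$. This image is contained in that of $j_*$. The opposite inclusion holds by definition.
\end{proof}

We say that $\beta\in H^{2k}(X,\R)$ is {\em $r$-null} if it is orthogonal to $\cS_r$. This means that $f^*\beta=0$ whenever $f:T\to X$ is a morphism from a smooth variety with $\dim(\phi f(T))<r$. The pullback of an $r$-null class by a morphism $\pi:X'\to X$ is $r$-null for $\phi\pi$.

\section{Convexity of Hodge norms}\label{convex}

Let $V$ be a compact complex manifold of dimension $n$. Let $\omega_t=\omega_0+t\eta$ be K\"ahler forms on $V$, for $t$ in an interval, where $\eta$ is a closed real $(1,1)$-form of arbitrary sign. We denote by $(\ ,\ )_t$ and $\|\ \|_t$ the inner product and norm on $H^\bullet(V,\R)$ given by the $L^2$ product of $\omega_t$-harmonic representatives. The norm of a class is at most the $L^2$ norm of any closed form representing it, and
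\begin{equation}\label{cs}
\Big|\int_V\gamma\cup\delta\Big|\le\|\gamma\|_t\,\|\delta\|_t.
\end{equation}

The ideas of this section come from the theory of variations of Hodge structure. The cohomology of $V$ underlies such a variation over the complexified K\"ahler cone (see \cite{cat}, \cite{wang}). Log-convexity of the norm of a monodromy-invariant section, and the reduction of other norm estimates to that case, are used by Sabbah and Schnell in \cite[\S6]{ss}. We give direct proofs of what we need.

\begin{prop}\label{logconvex}
If $\gamma\in H^\bullet(V,\R)$ is nonzero and $[\eta]\cup\gamma=0$, the function $t\mapsto\log\|\gamma\|_t^2$ is convex.
\end{prop}

\begin{proof}
Let $L$ and $N$ be the cup products with $[\omega_t]$ and $[\eta]$. A star denotes the adjoint for $(\ ,\ )_t$, a dot denotes the derivative in $t$, and $\Lambda:=L^*$. Define a self-adjoint operator $R$, depending on $t$, by
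$$\frac{d}{dt}(u,v)_t=(Ru,v)_t\qquad\text{for all }u,v\in H^\bullet(V,\R).$$
We first show that
\begin{equation}\label{R}
R=[\Lambda,N].
\end{equation}

The harmonic representatives $u_t$ and $v_t$ depend smoothly on $t$. Their derivatives are exact, hence orthogonal to harmonic forms. In differentiating $(u,v)_t$, we therefore only need to differentiate the metric. At a given point, choose a coframe in which
$$\omega_t=\sqrt{-1}\sum_j\xi_j\wedge\overline\xi_j,\qquad \eta=\sqrt{-1}\sum_j\eta_j\,\xi_j\wedge\overline\xi_j.$$
The forms $\xi_I\wedge\overline\xi_J$ stay orthogonal as the metric varies. The logarithmic derivative of $|\xi_I\wedge\overline\xi_J|^2\,\omega_t^n$ is
$$\sum_{j=1}^n\eta_j-\sum_{j\in I}\eta_j-\sum_{j\in J}\eta_j,$$
which is also the eigenvalue of the pointwise operator $[\Lambda,\eta\wedge\cdot\,]$ on $\xi_I\wedge\overline\xi_J$. Hence
$$(Ru,v)_t=(\eta\wedge u_t,\omega_t\wedge v_t)_{L^2}-(\eta\wedge\Lambda u_t,v_t)_{L^2}.$$
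The forms $\omega_t\wedge v_t$ and $\Lambda u_t$ are harmonic. In each term, the first argument is thus closed and the second harmonic, so the first can be replaced by its harmonic part. This gives (\ref{R}).

Since $[L,\Lambda]$ acts on $H^i$ by $i-n$, and $N$ has degree 2 and commutes with $L$, we have
$$[R,L]=[[\Lambda,L],N]=-2N,\qquad\text{hence}\qquad[\Lambda,R]=-2N^*.$$
Differentiating $(\Lambda u,v)_t=(u,Lv)_t$ gives $\dot\Lambda=N^*+[\Lambda,R]=-N^*$. By (\ref{R}), we get $\dot R=NN^*-N^*N$. The function $F(t)=\|\gamma\|_t^2$ therefore satisfies
$$\dot F=(R\gamma,\gamma)_t,\qquad\ddot F=\|R\gamma\|_t^2+\|N^*\gamma\|_t^2-\|N\gamma\|_t^2.$$
As $N\gamma=0$, the Cauchy--Schwarz inequality yields $F\ddot F\ge\dot F^2$.
\end{proof}

The case $m>0$ of the following variant is needed only for $r<k$.

\begin{coro}\label{nilp}
Let $m\ge0$. There are positive constants $c_0,\dots,c_m$, depending only on $m$, such that if $\gamma\ne0$ and $[\eta]^{m+1}\cup\gamma=0$, the function
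$$F(t):=t^{-m}\sum_{i=0}^mc_i\,\big\|[t\eta]^i\cup\gamma\big\|_t^2$$
is log-convex for $t>0$.
\end{coro}

\begin{proof}
Let $\zeta$ be the Fubini--Study form on $\P^m$ and let $c_i$ be the squared norm of $[\zeta]^{m-i}$ for $\zeta$. Its squared norm for $t\zeta$ is $c_it^{2i-m}$. Endow $V\times\P^m$ with the K\"ahler forms $\omega_t+t\zeta$. The class
$$\sum_{i=0}^m(-1)^i\,([\eta]^i\cup\gamma)\otimes[\zeta]^{m-i}$$
is annihilated by $[\eta]+[\zeta]$. Its terms are orthogonal, so its squared norm is $F(t)$. Now apply Proposition \ref{logconvex}.
\end{proof}

\section{The inequality}\label{secineq}

\subsection{Subvarieties which meet the discriminant in small dimension}

The heart of the proof is the following estimate.

\begin{prop}\label{key}
Assume that $X$ is smooth and $\phi$ is surjective. Let $B\subsetneq Y$ be a closed algebraic subset such that $U:=Y\setminus B$ is smooth and $\phi$ is smooth over $U$. Let $1\le r\le k$, let $0<\theta<\frac12$, and let $\beta\in H^{2k}(X,\R)$ be $r$-null. There is a constant $C$ such that
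\begin{equation}\label{goal}
\Big|\int_Z\beta\Big|\le C\,d_0(Z)^{1-\theta}\,d_r(Z)^\theta
\end{equation}
for every $k$-dimensional subvariety $Z\subset X$ with $\dim(\phi(Z)\cap B)<r$.
\end{prop}

\begin{proof}
We may assume that $h$ is very ample, that $\ell$ is the pullback of a very ample class, and that $h-\ell$ is nef. Writing $d_i:=d_i(Z)$, we then have $d_0\ge\dots\ge d_k\ge0$. If $\dim(\phi(Z))<r$, then $\int_Z\beta=0$. So we assume $\dim(\phi(Z))\ge r$. Then $d_r>0$ and $\phi(Z)\not\subset B$. Set
$$y:=\dim(Y),\qquad e:=\dim(X)-y,\qquad n:=k+e,\qquad m:=k-r.$$

\medskip
\noindent{\bf Step 1. Data independent of $Z$.}
Let $X_U:=\phi^{-1}(U)$ and let $M^0$ be the connected component of the smooth scheme $X_U\times_UX_U$ which contains the diagonal. Apply (F2) to the closure of $M^0$ in $X\times X$. We obtain a smooth variety $M$ with two morphisms $p_1,p_2:M\to X$ such that $\phi p_1=\phi p_2$, and $M^0$ is the part of $M$ lying over $U$. We also obtain an effective $\Q$-divisor $E$ lying over $B$ such that $h_1+h_2-E$ is ample, where $h_i:=p_i^*h$.

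The morphism $p_1:M^0\to X_U$ is smooth and proper of relative dimension $e$. Its fibers are connected, because its Stein factorization is a connected \'etale cover of $X_U$ with a section. Let $\Delta\subset M$ be the closure of the diagonal, and let $\delta\in H^{2e}(M,\R)$ be its class.

Fix closed forms $\tilde\beta$ and $\tilde\delta$ representing $\beta$ and $\delta$. Fix K\"ahler forms $\omega_X$ in the class $h$ and $\omega_M$ in the class $h_1+h_2-E$, and a number $c\in(0,1]$ such that $\omega_M\ge c\,p_2^*\omega_X$. From now on, $C$ denotes various constants which depend only on the data of the proposition and on these choices. They do not depend on $Z$ or on any later choice.

\medskip
\noindent{\bf Step 2. The fiber product.}
Let $\widetilde Z\to Z$ be a desingularization and set $V^0:=\widetilde Z\times_{X,p_1}M^0$. This is smooth and connected of dimension $n$. Let $V$ be a desingularization of its closure in $\widetilde Z\times M$, isomorphic over $V^0$, and let $g:V\to M$ be the projection. The complement $V\setminus V^0$ lies over $\phi(Z)\cap B$. We keep the notation $h_1$, $h_2$, $E$ for the pullbacks to $V$, and we set
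$$\gamma:=g^*p_2^*\beta\in H^{2k}(V,\R).$$
This class is $r$-null for the morphism $V\to Y$. Since $\dim(\phi(Z)\cap B)<r$, it vanishes on every smooth variety mapping to $V\setminus V^0$.

\begin{lemm}\label{identities}
We have $\displaystyle\int_Z\beta=\int_V\gamma\cup g^*\delta$ and $(h_1-E)^{m+1}\cup\gamma=0$.
\end{lemm}

\begin{proof}
Over $U$, the scheme $g^{-1}(\Delta)$ is the base change to $\widetilde Z$ of the diagonal section of $p_1$. It is smooth of codimension $e$, and its closure $\Sigma\subset V$ is mapped birationally onto $Z$ by $p_2g$. By the localization sequence for Chow groups, $g^*\delta-[\Sigma]$ is the class of a $k$-cycle supported on $V\setminus V^0$. The class $\gamma$ has integral 0 over each component of that cycle. This proves the first formula.

Likewise, $\gamma$ vanishes on a desingularization of each component of $E$, so $E\cup\gamma=0$ by the projection formula. Finally, $h_1^{m+1}$ is the class of the preimage under $p_1g$ of a general linear section of codimension $m+1$. This preimage is smooth by Bertini's theorem. Its image in $Z$ has dimension $k-m-1=r-1$, so its image in $Y$ has dimension $<r$ and $\gamma$ vanishes on it. Thus $h_1^{m+1}\cup\gamma=0$, and the second formula follows.
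\end{proof}

\medskip
\noindent{\bf Step 3. Volumes.}
For $0\le t\le1$, the class
$$h_2+t(h_1-E)=(1-t)h_2+t(h_1+h_2-E)$$
is nef on $V$. Let $v(t)$ be its top self-intersection number.

\begin{lemm}\label{volume}
For $0<t\le1$, we have $v(t)\le C\sum_{i=0}^kt^{k-i}d_i$.
\end{lemm}

\begin{proof}
The map $(p_1g,p_2g)$ sends $V$ birationally onto a subvariety $\overline V\subset Z\times X$ of codimension $y$. Since $Z\times_YX$ has pure dimension $n$ over $U$, the variety $\overline V$ is one of its irreducible components. By (F1),
$$v(t)\le\int_{\overline V}(th_1+h_2)^n.$$

Let $\ell_1$ and $\ell_2$ be the two pullbacks of $\ell$ to $Z\times X$. The diagonal of a projective space is cut out by bilinear forms, so $Z\times_YX$ is the common zero set of sections of a line bundle of class $\ell_1+\ell_2$. No subvariety strictly containing $\overline V$ lies in this zero set. We can therefore construct a chain of subvarieties
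$$Z\times X=P_0\supset P_1\supset\dots\supset P_y=\overline V$$
in which $P_{j+1}$ is a component of an effective Cartier divisor of class $\ell_1+\ell_2$ on $P_j$. As $\ell_1+\ell_2$ and $th_1+h_2$ are nef, this gives
$$\int_{\overline V}(th_1+h_2)^n\le\int_{Z\times X}(\ell_1+\ell_2)^y(th_1+h_2)^n.$$
The right-hand side equals
$$\sum_{i=0}^{\min(k,y)}\binom yi\binom n{k-i}\Big(\int_X\ell^{y-i}h^{e+i}\Big)\,t^{k-i}d_i,$$
whose coefficients are independent of $Z$.
\end{proof}

\medskip
\noindent{\bf Step 4. Hodge norms.}
We may assume $\gamma\ne0$. Choose a K\"ahler form $\kappa$ on $V$ and $\eps>0$, and set
$$\omega_0:=g^*p_2^*\omega_X+\eps\kappa,\qquad\eta:=g^*(\omega_M-p_2^*\omega_X),\qquad\omega_t:=\omega_0+t\eta.$$
For $0\le t\le1$, the form $\omega_t$ is K\"ahler and
\begin{equation}\label{forms}
\omega_t\ge c\,\omega_0\ge c\,g^*p_2^*\omega_X,\qquad\omega_t\ge t\,g^*\omega_M.
\end{equation}
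The number $v_\eps(t):=\int_V\omega_t^n$ tends to $v(t)$ as $\eps\to0$. We have $[\eta]=h_1-E$, so by Lemma \ref{identities}, the function $F$ of Corollary \ref{nilp} is log-convex on $(0,1]$.

By (\ref{forms}), the differential of $p_2g:(V,\omega_t)\to(X,\omega_X)$ has norm at most $c^{-1/2}$. Moreover, the eigenvalues of $t\eta=\omega_t-\omega_0$ with respect to $\omega_t$ lie between $1-c^{-1}$ and $1$. For $0\le i\le m$, the closed forms $(t\eta)^i\wedge g^*p_2^*\tilde\beta$ thus have pointwise $\omega_t$-norm at most $C$. It follows that
\begin{equation}\label{Fbound}
F(t)\le C\,t^{-m}v_\eps(t)\qquad(0<t\le1),
\end{equation}
with $C$ independent of $t$, $\eps$, and $\kappa$.

Set $s:=1-2\theta\in(0,1)$. By the last inequality in (\ref{forms}), the form $g^*\tilde\delta$ has pointwise $\omega_s$-norm at most $C$, so $\|g^*\delta\|_s^2\le Cv_\eps(s)$. Also $\|\gamma\|_s^2\le CF(s)$ by the definition of $F$. From Lemma \ref{identities} and (\ref{cs}), we get
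$$\Big|\int_Z\beta\Big|^2\le C\,F(s)\,v_\eps(s).$$
Let $0<t\le s$ and put $\mu:=(1-s)/(1-t)$. Then $2\theta\le\mu\le1$ and $s=\mu t+(1-\mu)$, so that
$$F(s)\le F(t)^\mu F(1)^{1-\mu}.$$
We insert (\ref{Fbound}), let $\eps$ tend to 0, and apply Lemma \ref{volume}, which in particular bounds $v(s)$ and $v(1)$ by $Cd_0$. The result is
\begin{equation}\label{almost}
\Big|\int_Z\beta\Big|^2\le C\,d_0^{2-\mu}\Big(\sum_{i=0}^kt^{r-i}d_i\Big)^\mu\qquad(0<t\le s),
\end{equation}
with $C$ independent of $t$.

\medskip
\noindent{\bf Step 5. Choice of $t$.}
The Khovanskii--Teissier inequalities (\cite[\S1.6]{laz}) say that $d_i^2\ge d_{i-1}d_{i+1}$. The ratios $d_i/d_{i-1}$ are therefore nonincreasing as long as they are defined. With $\rho:=d_r/d_{r-1}\in(0,1]$, this gives $d_i\le\rho^{i-r}d_r$ for all $i$. For $t=s\rho$, the sum in (\ref{almost}) is then at most $Cd_r$. Since $d_r\le d_0$ and $\mu\ge2\theta$, we conclude that
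$$\Big|\int_Z\beta\Big|^2\le C\,d_0^2\,(d_r/d_0)^\mu\le C\,d_0^2\,(d_r/d_0)^{2\theta}.$$
This is (\ref{goal}).
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{ineq}]
Let $\beta\in H^{2k}(X,\R)$ be $r$-null. We claim that (\ref{goal}) holds for all $k$-dimensional subvarieties $Z\subset X$, with a single constant. If $\phi$ is a smooth morphism of smooth varieties, this is Proposition \ref{key} with $B=\varnothing$.

If $r=k$, we use induction on $\dim(X)$. By Lemma \ref{strata}, we may assume that $X$ is smooth. We replace $Y$ by $\phi(X)$ and choose $B$ as in Proposition \ref{key}, using generic smoothness. If $\phi(Z)\not\subset B$, then
$$\dim(\phi(Z)\cap B)<\dim(\phi(Z))\le k,$$
and the proposition applies. Otherwise, $Z$ lies in one of the finitely many components of $\phi^{-1}(B)$. The restriction of $\beta$ to that component is $k$-null, and the induction hypothesis applies. This proves the claim.

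By H\"older's inequality, the bound
\begin{equation}\label{psef}
|\langle\alpha,\beta\rangle|\le C\,d_0(\alpha)^{1-\theta}d_r(\alpha)^\theta
\end{equation}
extends from subvarieties to effective real cycles, with the same constant. It extends to pseudo-effective classes by continuity. The theorem follows by letting $\beta$ run through a basis of the orthogonal of $\cS_r$.
\end{proof}

\section{The Weak Conjecture}\label{secweak}

It remains to pass from supports to cycles. The following lemma is standard. The conclusion of its second part was conjectured in general by Voisin, who derived it from the Lefschetz standard conjecture (\cite{voi2}).

\begin{lemm}\label{lift}
Let $j:T\to X$ be a morphism from a finite disjoint union of smooth varieties, and let $\alpha\in j_*H_{2k}(T,\R)$ be an algebraic class.

{\rm (i)} The class $\alpha$ is the image of a real linear combination of Hodge classes in $H_{2k}(T,\Q)$. If $\dim(T)\le k+1$, it is the image of an algebraic class.

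{\rm (ii)} Assume that $X$ is smooth, and that Conjecture $D$ holds for cycles of dimension $k$ on $X$ and for cycles of codimension $k$ on $T$. Then $\alpha$ is the image of an algebraic class.
\end{lemm}

\begin{proof}
The image of $j_*$ and the space of algebraic classes are defined over $\Q$. So is their intersection, and we may work with rational coefficients.

(i) The map $j_*$ is a morphism of mixed Hodge structures (\cite{del}). Its source is pure and polarizable, so a direct summand of the source maps isomorphically onto the image. A cycle class in the image is a Hodge class, and hence lifts to a Hodge class. If $\dim(T)\le k+1$, the lift is algebraic by the Lefschetz $(1,1)$-theorem.

(ii) Let $\beta\in H^{2k}(X,\Q)$ be a cycle class orthogonal to the images of all $k$-cycles of $T$. Then $j^*\beta$ is numerically trivial, hence zero, and so $\langle\alpha,\beta\rangle=0$. Since this holds for all such $\beta$, the class $\alpha$ is numerically equivalent to the image of a rational $k$-cycle of $T$. By the hypothesis on $X$, the two homology classes are equal.
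\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\phi_*\alpha=0$, then $d_k(\alpha)=0$ by the projection formula. Theorem \ref{ineq} gives $\alpha\in\cS_k$. We conclude by Lemmas \ref{support} and \ref{lift}(i).
\end{proof}

Note that this proof uses only the hypothesis $d_k(\alpha)=0$.

\begin{proof}[Proof of Theorem \ref{cases}]
(a) Write $\alpha$ as a limit of classes of effective real cycles, and lift their components to the varieties $X_\nu$ of Lemma \ref{strata}. The lifted cycles have bounded degrees. By (F3), after passing to a subsequence, we obtain
$$\alpha=\sum_\nu\pi_{\nu*}\alpha_\nu,$$
where each $\alpha_\nu$ is pseudo-effective and $0\le d_k(\alpha_\nu)\le d_k(\alpha)=0$. We may thus assume that $X$ is smooth. By Theorem \ref{main} and Lemma \ref{lift}(ii), the class $\alpha$ is then a combination of classes of $k$-dimensional subvarieties of $\phi^{-1}(W)$. These are contracted, since $\dim(W)<k$.

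(b) If $\dim(\phi(X))<k$, every $k$-dimensional subvariety is contracted. Otherwise, the set $W$ of Theorem \ref{main} is a proper subset of $\phi(X)$, so $\dim(T)\le\dim(X)-1$. If $k\ge\dim(X)-2$, we get $\dim(T)\le k+1$. If the fibers have dimension at most 2, we again have $\dim(T)\le\dim(W)+2\le k+1$. In both cases, Lemma \ref{lift}(i) applies. If $X$ is abelian and $k=2$, the hypotheses of Lemma \ref{lift}(ii) hold by \cite{lie}.

(c) Numerical equivalence on a possibly singular variety $X$ is defined by pairing cycles with polynomials in Chern classes of vector bundles (see \cite[\S2]{fl1}). Let $k\le2$ and let $\alpha$ be a pseudo-effective numerical class with zero pushforward. It is enough to show that $\langle\alpha,\beta\rangle=0$ for each such polynomial $\beta$, rational of weight $k$, which vanishes on all contracted $k$-dimensional subvarieties.

Let $f:T\to X$ be a morphism from a smooth variety with $\dim(\phi f(T))<k$. Then $f^*\beta$ is a numerically trivial cycle of codimension $k\le2$, so its cohomology class vanishes by \cite[Corollary 1]{lie}. The cohomology class of $\beta$ is therefore $k$-null, and (\ref{psef}) holds with $r=k$ for all effective cycles. Both sides depend continuously on the numerical class. Since $d_k(\alpha)=0$, we obtain $\langle\alpha,\beta\rangle=0$.

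Finally, assume $\dim(X)\le5$ and $k\ge3$. By (F3), a pseudo-effective numerical class lifts to a pseudo-effective homology class with the same degrees. As $k\ge\dim(X)-2$, the proof of (b) applies to this lift.
\end{proof}

\begin{rema}\label{abelian}
The Weak Conjecture contains algebraicity statements in which positivity plays no role. Let $\phi:X\to Y$ be an abelian scheme over a smooth variety. On the graded piece of $H_{2k}(X,\R)$ coming from the homology of degree $i$ of the fibers, in the Leray--Serre spectral sequence, multiplication by 2 acts as $2^i$. The operators $4^{-kq}[2^q]_*$ therefore converge, as $q\to\infty$, to a projector onto the image $\cS_1$ of the homology of a fiber. This projector preserves pseudo-effectivity. So every algebraic class in $\cS_1$ is a difference of two pseudo-effective classes killed by $\phi_*$. The Weak Conjecture thus predicts that every algebraic class in $\cS_1$ is a combination of classes of contracted subvarieties, which is a statement of the same kind as Lemma \ref{lift}(ii).
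\end{rema}

\section{Products and the generalized Hodge conjecture}\label{products}

We now apply Theorem \ref{ineq} to the projections of a product $X_1\times X_2$ of smooth varieties. In this section, $h_1$ and $h_2$ are the pullbacks of ample classes on the two factors.

\begin{theo}\label{bidegrees}
Let $\alpha\in H_{2k}(X_1\times X_2,\R)$ be pseudo-effective, and let $0\le a\le b\le k$. Assume that $\langle\alpha,h_1^ih_2^{k-i}\rangle=0$ unless $a\le i\le b$. Then $\alpha$ comes from the homology of a product $W_1\times W_2$ of closed algebraic subsets with $\dim(W_1)\le b$ and $\dim(W_2)\le k-a$. If $b\le a+1$, it is a real linear combination of classes of subvarieties of $W_1\times W_2$.
\end{theo}

\begin{proof}
Take $h=h_1+h_2$. For the morphism $\pr_1$, we have $\alpha\in\cS_{b+1}$. This is clear if $b=k$, and otherwise follows from Theorem \ref{ineq}, since $d_{b+1}(\alpha)=0$. By Lemma \ref{support}, there is a set $W_1$ of dimension $\le b$ such that $\alpha\in I_1\otimes H_\bullet(X_2,\R)$, where $I_1$ is the image of the homology of a desingularization $\widetilde W_1$. In the same way, $\alpha\in H_\bullet(X_1,\R)\otimes I_2$, where $I_2$ comes from a set $W_2$ of dimension $\le k-a$. Hence $\alpha$ lies in $I_1\otimes I_2$, the image of the homology of $\widetilde W_1\times\widetilde W_2$. The last assertion follows from Lemma \ref{lift}(i).
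\end{proof}

From now on, $X$ is smooth of dimension $n$ and $X_1=X_2=X$. The case $a=b$ gives an unconditional algebraicity statement in any codimension.

\begin{coro}
Let $f:X\dashrightarrow X$ be a dominant rational map, let $\Gamma_q$ be the graph of $f^q$, and set $\deg_i(f^q):=\int_{\Gamma_q}h_1^{n-i}h_2^i$. Assume that for some $p$, we have $\deg_i(f^q)=o(\deg_p(f^q))$ for all $i\ne p$. For every $\xi\in H^{2p}(X,\R)$, the sequence $(f^q)^*\xi/\deg_p(f^q)$ is bounded and all its cluster values are algebraic.
\end{coro}

The hypothesis holds when the $p$-th dynamical degree of $f$ exceeds all the others.

\begin{proof}
The classes $[\Gamma_q]/\deg_p(f^q)$ are bounded by (F3). Theorem \ref{bidegrees} applies to each of their cluster values with $a=b=n-p$. Such a value is thus a combination of classes $[Z_1\times Z_2]$, with $\dim(Z_1)=n-p$ and $\dim(Z_2)=p$. As a correspondence, $[Z_1\times Z_2]$ sends $\xi$ to $(\int_{Z_2}\xi)[Z_1]$.
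\end{proof}

Our last result is a criterion for geometric coniveau.

\begin{theo}\label{ghc}
Let $1\le c\le n$ and let $\Gamma\in H^{2n}(X\times X,\Q)$ be a cycle class such that $\Gamma\cup h_2^{n-c+1}=0$. Consider the following conditions.

{\rm (i)} The class $\Gamma+\lambda\,h_2^c(h_1+h_2)^{n-c}$ is pseudo-effective for some $\lambda\in\R$.

{\rm (ii)} The class $\Gamma$ vanishes on $X\times(X\setminus W)$ for some closed algebraic subset $W\subset X$ of codimension $\ge c$.

Then {\rm (i)} implies {\rm (ii)}. If Conjecture $D$ holds, the two conditions are equivalent.
\end{theo}

\begin{proof}
We use the smooth morphism $\pr_2$, with $k=n$ and $r=n-c+1$. The class in (i) has $d_r=0$. If it is pseudo-effective, it lies in $\cS_r$ by Theorem \ref{ineq}. The class $h_2^c(h_1+h_2)^{n-c}$ also lies in $\cS_r$. So $\Gamma\in\cS_r$, and Lemma \ref{support} gives (ii).

Conversely, (ii) implies that $\Gamma$ comes from the homology of a desingularization of $X\times W$ (\cite[8.2.8]{del}). Under Conjecture $D$, Lemma \ref{lift}(ii) shows that $\Gamma$ is a combination of classes of $n$-dimensional subvarieties $Z\subset X\times W$. Choose $c$ hypersurfaces of large degree in $X$ which contain $W$ and meet properly, and pull them back by $\pr_2$. For each $Z$, add $n-c$ general hypersurfaces of large degree in $X\times X$ containing $Z$. These $n$ hypersurfaces meet properly, and $Z$ is a component of their intersection. Hence $\lambda h_2^c(h_1+h_2)^{n-c}-[Z]$ is effective for $\lambda\gg0$, and (i) follows.
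\end{proof}

Take for instance $c=1$ and $\Gamma=[\Delta_X-x\times X]$, where $x\in X$. By the K\"unneth formula, condition (ii) says that all the cohomology of $X$ of positive degree is supported on a divisor. When $H^{i,0}(X)=0$ for all $i>0$, this is predicted by the generalized Hodge conjecture (\cite{gro}). For such $X$, Debarre, Jiang, and Voisin showed that the class in (i) contains a positive current for $\lambda\gg0$, and they deduced (ii) from their conjecture on currents (\cite[\S6]{djv}). They also asked whether this class is pseudo-effective. By Theorem \ref{ghc}, a positive answer gives (ii) with no further hypothesis, and under Conjecture $D$ their question is equivalent to this case of the generalized Hodge conjecture.

\end{document}
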